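\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openQ}[theorem]{Open Question}

\newcommand{\U}{\mathcal{U}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\GQ}{\mathcal{GQ}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf Pure Private Data Release via Learning,\\ with Quadratically Less Data}
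\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hardt, Rothblum and Servedio showed that an efficient algorithm for learning thresholded sums of predicates from $b$ examples yields an efficient $\eps$-differentially private algorithm for releasing the associated counting queries. At constant accuracy, their reduction needs a database of size $\tilde O(b/\eps)$. We lower this to $\tilde O(\sqrt{bd}/\eps)$, where $d$ is the number of bits in a record. Privacy remains pure, the running time remains polynomial, and less is assumed of the learner. The bound is optimal up to a factor $O(\sqrt{\log b})$ among efficient reductions that use the predicate as a black box.

The main tool is a composition theorem for pure differential privacy with square-root growth. Its algorithm, on rare occasions, mixes a few random records into the database. It never enumerates the data domain.

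We also give two $\eps$-differentially private algorithms for conjunctions, both accurate on every query:
\begin{enumerate}
\item For each fixed $k$, all $k$-way conjunctions can be released with error $\alpha$ in polynomial time from $\tilde O(d^{(\lceil k/2\rceil+1)/2}/\eps\alpha^2)$ records. Efficient algorithms with exponent $k/4+O(1)$ were previously known under approximate differential privacy.
\item All $2^d$ conjunctions can be released with constant error using time and database size $2^{\tilde O(d^{1/3})}$. The previous best running time for worst-case error was $2^{\tilde O(\sqrt d)}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

A curator holds a database of $n$ records from the domain $\U=\zo^d$ and wants to publish approximate answers to a large family $\Q$ of counting queries. Differential privacy~\cite{DMNS06} requires that no one record noticeably change the distribution of what is published. Given time exponential in $d$, very small databases suffice~\cite{BLR08}. We ask how much data is needed when the curator must be efficient.

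Hardt, Rothblum and Servedio~\cite{HRS12} gave a general answer. They regard the database as a function from queries to answers, and run a non-private learning algorithm on thresholds of that function. Each labeled example costs one noisy look at the data. Under pure ($\delta=0$) differential privacy these costs add up, so the database must be larger than the learner's sample complexity $b$. They observe that size about $\sqrt b$ suffices if one settles for $(\eps,\delta)$-differential privacy.

\paragraph{This Work.}
We show that the square root can be had with pure privacy and in polynomial time. The price is a factor $\sqrt d$, and we prove that a black-box reduction must pay it. In the applications of~\cite{HRS12}, $b$ is a large polynomial in $d$ or is superpolynomial, so the saving is substantial and approaches a full square root as $b$ grows.

\subsection{A Reduction with Square-Root Database Size}

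Counting queries are described by a predicate $P\colon\Q\times\U\to\zo$. Each record $u$ defines a function $p_u=P(\cdot,u)$ on $\Q$. An \emph{$n'$-threshold} compares the average of $n'$ such functions with a fixed number. A release algorithm is \emph{$(\alpha,\beta,\gamma)$-accurate} if, with probability $1-\beta$, it has error at most $\alpha$ on all but a $\gamma$ fraction of the query distribution. Full definitions are in Section~\ref{sec:setup}.

\begin{theorem}[Main result, simplified]\label{thm:intro}
Suppose that $n'$-thresholds can be learned under every distribution from $b$ random examples, with error $\Theta(\alpha\gamma)$ and failure probability $\Theta(\alpha\beta)$, where $n'=\Theta(\log|\Q|/\alpha^2)$. Then there is an $\eps$-differentially private, $(\alpha,\beta,\gamma)$-accurate, distribution-free release algorithm for databases of size
\[
n\ \ge\ \tilde O\left(\frac{\sqrt{b\,d}}{\eps\alpha}\right),
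\]
where $\tilde O$ hides logarithmic factors in $b$, $1/\alpha$ and $1/\beta$. Its running time is polynomial in that of the learner and in $n$, $d$, $1/\alpha$ and $\log(1/\beta)$.
\end{theorem}

From the same hypothesis, \cite{HRS12} obtain $\tilde O(b/\eps\alpha\gamma)$. The general statement is Theorem~\ref{thm:main}. Like the main theorem of~\cite{HRS12}, it covers learners that make oracle queries and work only for certain distributions, so it also applies to their learners for parity and $\mathrm{AC}^0$ queries. Up to constants, it never needs more data than their theorem. Theorem~\ref{thm:lower} is the accompanying lower bound.

The improvement comes from a result that does not mention learning (Corollary~\ref{cor:sq}). \emph{Any $m$ adaptively chosen counting queries can be answered to within $\tau$, with pure privacy and in polynomial time, from $\tilde O(\sqrt{md}/\eps\tau)$ records.}

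\paragraph{Related Work: Pure Privacy.}
To our knowledge, every earlier pure mechanism that answers $m$ arbitrary counting queries in time $\poly(m,n,d)$ needs $n=\Omega(m)$. This includes the Laplace mechanism~\cite{DMNS06} and its refinement by Steinke and Ullman~\cite{SU16}. Square-root composition is due to Dwork, Rothblum and Vadhan~\cite{DRV10} and has $\delta>0$. Removing $\delta$ by randomizing the output, as in~\cite{LWMW25}, requires $\log(1/\delta)$ to grow with the dimension of the output, which cancels the gain.

Much more is known when time polynomial in $|\U|=2^d$, or unbounded time, is allowed. Hardt and Talwar~\cite{HT10} and Nikolov~\cite{Nik23} obtain sublinear dependence on $m$ by working with the convex hull of all $|\U|$ answer vectors. Fitzsimons~\cite{Fit26} recently proved the conjectured rate for pure query release by repairing the distribution of an algorithm's transcripts. Zou~\cite{Zou26} approaches pure query release by randomizing the input, with running time polynomial in $|\U|$. These last two works are the closest in spirit to our composition theorem, which also randomizes the input in order to control unlikely transcripts. Time polynomial in $d$ has been reached for particular families, notably two-way marginals~\cite{Nik23,Pure26}. Our theorem needs no structure in the queries.

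On the negative side, Ullman~\cite{Ull13} showed that, if one-way functions exist, no efficient private algorithm answers $n^{2+o(1)}$ arbitrary queries.

\subsection{Applications (Part I): $k$-way Conjunctions}

A conjunction $q\subseteq[d]$ is satisfied by $u$ if $u_j=1$ for all $j\in q$, and it is $k$-way if $|q|\le k$. Negated attributes are handled by doubling $d$.

\begin{theorem}\label{thm:intro-k}
For each fixed $k$, a polynomial-time $\eps$-differentially private algorithm answers all $k$-way conjunctions to within $\alpha$, with probability $1-\beta$, provided that
\[
n\ \ge\ \tilde O\left(\frac{d^{(\lceil k/2\rceil+1)/2}}{\eps\alpha^2}\right).
\]
\end{theorem}

\paragraph{Related Work on $k$-way Conjunctions.}
Dwork, Nikolov and Talwar~\cite{DNT15} reach the exponent $\lceil k/2\rceil/2$ with $(\eps,\delta)$-privacy. With pure privacy, Nikolov's mechanism for two-way marginals~\cite{Nik23}, applied to products of $\lceil k/2\rceil$ attributes, has exponent $\lceil k/2\rceil$ and bounds the mean squared error. Our exponent is smaller for every $k\ge3$, and our guarantee is for the maximum error.

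For constant $\alpha$, Thaler, Ullman and Vadhan~\cite{TUV12} improved the bound of~\cite{HRS12} to $d^{O(\sqrt k)}$. Theorem~\ref{thm:intro-k} can be combined with their method (Remark~\ref{rem:tuv}). This lowers the constant in the exponent but not its order.

\subsection{Applications (Part II): All Conjunctions}

\begin{theorem}\label{thm:all}
There is an $\eps$-differentially private algorithm whose synopsis, with probability $1-\beta$, answers every conjunction $q\subseteq[d]$ to within $\alpha$, provided that
\[
n\ \ge\ d^{O\left(d^{1/3}\log^{2/3}(1/\alpha)\right)}\cdot\frac{\log(1/\beta)}{\eps\alpha}.
\]
Constructing the synopsis, and evaluating it on a query, take time $\poly(n)$.
\end{theorem}

\paragraph{Related Work on All Conjunctions.}
A bound of $2^{\tilde O(d^{1/3})}$ was proved in~\cite{HRS12} for most queries from a given distribution. For worst-case error, the best running time was $2^{\tilde O(\sqrt d)}$~\cite{TUV12}; see~\cite{CTUW14} for slower algorithms on smaller databases. We use the decision tree decomposition of Klivans and Servedio~\cite{KS04}. In~\cite{HRS12} that tree appears only in the analysis, whereas we build it privately and publish it. Branching on heavy coordinates found by statistical queries also appears in the agnostic learner of Diakonikolas, Kane and Ren~\cite{DKR25}. The gain in Theorem~\ref{thm:all} comes from publishing the tree; our composition theorem affects only the constant in its exponent.

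\section{Preliminaries}

\paragraph{Data sets and differential privacy.}
Let $\U=\zo^d$ with $d\ge2$. Two databases in $\U^n$ are \emph{adjacent} if they differ in at most one record.

\begin{definition}[\cite{DMNS06}]
An algorithm $\A$ is \emph{$\eps$-differentially private} if $\Pr[\A(D)\in Y]\le e^\eps\Pr[\A(D')\in Y]$ for all adjacent $D,D'$ and all sets $Y$ of outputs.
\end{definition}

We write $x_D\in\R^\U$ for the empirical distribution of $D$, and $\ip gx=\sum_u g(u)x_u$. Adjacent databases satisfy $\|x_D-x_{D'}\|_1\le2/n$.

\paragraph{Counting queries.}
A \emph{counting query} asks for $\ip g{x_D}$, where $g\colon\U\to\zo$. For a finite set $\Q$ and a predicate $P\colon\Q\times\U\to\zo$, we use the notation of~\cite{HRS12}:
\[
f^D(q)=\frac1{|D|}\sum_{u\in D}P(q,u),\qquad f^D_t(q)=\I\{f^D(q)\ge t\}.
\]

\paragraph{Conventions.}
Throughout, $0<\eps\le1$ and $0<\alpha,\beta,\gamma\le1/2$. As is usual for the Laplace and exponential mechanisms, we allow exact real arithmetic and exact sampling from explicitly given distributions. Evaluating a predicate on a record counts as one step.

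\section{Pure Private Data Release via Learning Thresholds}

Section~\ref{sec:setup} recalls the framework of~\cite{HRS12}. Section~\ref{sec:statement} states our upper and lower bounds, and Section~\ref{sec:overview} explains the ideas.

\subsection{Data release, oracle access and learning}\label{sec:setup}

Let $\GQ$ be a set of distributions on $\Q$. An algorithm has \emph{sampling access} to $G\in\GQ$ if it can draw from $G$. It has \emph{evaluation access} if it can also look up the probabilities $G[q]$.

\begin{definition}[Data release]
A release algorithm receives $D\in\U^n$ and access to $G$, and outputs a \emph{synopsis} $S\colon\Q\to[0,1]$. It is \emph{$(\alpha,\beta,\gamma)$-accurate over $\GQ$} if, for every $D$ and $G\in\GQ$, with probability at least $1-\beta$,
\[
\Pr_{q\sim G}\big[\,|S(q)-f^D(q)|>\alpha\,\big]\le\gamma .
\]
It is \emph{distribution-free} if $\GQ$ contains all distributions.
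\end{definition}

\begin{definition}[Restricted access]\label{def:access}
\emph{Approximate $G$-restricted access} to $f\colon\Q\to\zo$ consists of independent examples $(q,f(q))$ with $q\sim G$, together with an oracle. On input $q$, the oracle returns $(0,\bot)$ if $G[q]=0$, and $(c\cdot G[q],f(q))$ otherwise. Here $c\in[1/3,3]$ does not depend on $q$.
\end{definition}

\begin{definition}[Learning thresholds]
An algorithm $\Le$ \emph{learns thresholds over $\GQ$} if the following holds for all $n',t,\gamma',\beta'$, all $D'\in\U^{n'}$ and all $G\in\GQ$. Given $n',t,\gamma',\beta'$ and approximate $G$-restricted access to $f^{D'}_t$, with probability at least $1-\beta'$ it outputs $h\colon\Q\to\zo$ such that $\Pr_{q\sim G}[h(q)\ne f^{D'}_t(q)]\le\gamma'$. We let $b(n',\gamma',\beta')$ bound its total number of examples and oracle calls.
\end{definition}

\begin{definition}[Smooth extension]
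The \emph{$\mu$-smooth extension} of $\GQ$ consists of the distributions $G'$ that satisfy $G'\le\mu G$ pointwise for some $G\in\GQ$.
\end{definition}

\subsection{Statement of the main theorem}\label{sec:statement}

\begin{theorem}[Main result]\label{thm:main}
Suppose $\Le$ learns thresholds over the $3$-smooth extension of $\GQ$. Put
\[
K=\lceil3/\alpha\rceil,\quad n'=\lceil50K^2\ln(4|\Q|)\rceil,\quad \gamma'=\frac\gamma K,\quad\beta'=\frac\beta{4K},\quad b=b(n',\gamma',\beta').
\]
Let $m=b+\ln(K/\beta)$ if $\Le$ uses only random examples, and $m=Kb+\ln(K/\beta)$ otherwise. Let $M=m\ln(m/\beta)$. Then there is an $\eps$-differentially private release algorithm that is $(\alpha,\beta,\gamma)$-accurate over $\GQ$, provided that
\begin{equation}\label{eq:main}
n\ \ge\ \frac{C}{\eps\alpha}\sqrt{M\cdot\min\{M,\ \ln(|\U|/\beta)\}},
\end{equation}
where $C$ is an absolute constant. The algorithm uses sampling access to $G$ in the first case and evaluation access in the second. Its worst-case running time is polynomial in $n$, $d$, $1/\alpha$, $\log(1/\beta)$ and the running time of $\Le$ with parameters $n',\gamma',\beta'$.
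\end{theorem}

\begin{remark}
The main theorem of~\cite{HRS12} uses the same $n',\gamma',\beta'$ up to constants. It requires a learner for the larger $(2/\gamma)$-smooth extension. Ignoring logarithmic factors, the database sizes compare as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|cc}
Learner uses & \cite{HRS12} & Theorem~\ref{thm:main}\\\hline
random examples & $b/(\eps\alpha\gamma)$ & $\sqrt{bd}/(\eps\alpha)$\\
examples and oracle calls & $b/(\eps\alpha^2\gamma)$ & $\sqrt{bd}/(\eps\alpha^{3/2})$
\end{tabular}
\end{center}
\end{remark}

Both reductions use $P$ only by evaluating it. The next theorem limits all algorithms of this kind.

\begin{theorem}[Black-box lower bound]\label{thm:lower}
Let $d\ge32$, $100d\le b\le2^{d/8}$ and $\Q=[b]$. Let $\A$ make at most $2^{d/2}$ oracle calls to $P$ and output the list $(S(q))_{q\in\Q}$. Suppose that for every $P$, on databases of size $n$, $\A$ is $\eps$-differentially private and $(\frac1{36},\frac1{36},\frac1{36})$-accurate for the uniform distribution on $\Q$. Then $n\ge\sqrt{bd}/(300\eps)$.
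\end{theorem}

When $\Q=[b]$, memorizing $O(b)$ examples learns any function under any distribution, with any desired constant error and confidence. Theorem~\ref{thm:main} then gives $n=O(\sqrt{bd\log b}/\eps)$ for every $P$. So its dependence on $b$, $d$ and $\eps$ is tight up to $O(\sqrt{\log b})$.

\subsection{Informal proof overview}\label{sec:overview}

\paragraph{Slope and Curvature.}
Suppose the data is accessed only by tossing $\Lambda$ coins, each with a bias that depends smoothly on a counting query. Fix a sequence of outcomes, and let $p(x)$ be its probability when the empirical distribution is $x$. Pure privacy asks that $\ln p$ have slope $O(\eps n)$. For typical outcomes, the contributions of the coins cancel and the slope is about $\sqrt\Lambda$. For rare outcomes it can be as large as $\Lambda$. However, the \emph{second} derivative of $\ln p$ is at least $-\Lambda$ for every outcome.

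\paragraph{Phantom Records.}
A function with slope $s$ and second derivative at least $-\Lambda$ rises by at least $\theta s-\Lambda\theta^2/2$ over a step of length $\theta$. So it is enough to limit how much one step can raise the probability. We arrange this by letting the mechanism take such steps itself. With a small probability $\eta$, it moves $x$ a distance about $\theta$ toward a random signed record, and then repeats. Any particular step has probability about $\eta/|\U|$, so no step can raise the probability of an outcome by much more than $|\U|/\eta$. The bound on the second derivative survives this mixing. Choosing the best $\theta$ gives $s=O(\sqrt{\Lambda\ln(|\U|/\eta)})$. With probability at least $1-\eta$ no step is taken, and accuracy is unaffected.

\paragraph{Choosing the Thresholds.}
As in~\cite{HRS12}, we discard examples whose noisy answer is near the threshold. The remaining labels agree exactly with a threshold of a small database. We add one device: each threshold is chosen from two candidates whose discarded regions are disjoint. One of the two keeps at least half of the distribution. This removes the factor $1/\gamma$ from both the number of examples and the smoothness requirement.

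\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:lower}}

We first construct the private oracle, then give the reduction, and finally prove the lower bound.

\subsection{Softmax access and phantom records}

Our basic operation is the exponential mechanism of McSherry and Talwar~\cite{MT07} with linear scores.

\begin{definition}
A \emph{softmax query} consists of functions $g_1,\dots,g_R\colon\U\to[-1,1]$ and a number $\lambda\ge1$. Its \emph{answer at $x\in\R^\U$} is an index $i$, drawn with probability proportional to $\exp(\lambda\ip{g_i}x)$. An algorithm that asks softmax queries adaptively has \emph{cost $\Lambda$} if, on every execution, its values $\lambda^2$ sum to at most $\Lambda$.
\end{definition}

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
{\bf Input:} database $D$, cost bound $\Lambda\ge1$, and $\eta\in(0,1/2]$. Let $L=\ln(4|\U|/\eta)$.

\smallskip
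{\bf Setup.} If $\Lambda\le L$, put $\tilde x=x_D$. Otherwise:
\begin{enumerate}
\item Let $\theta=\frac12\sqrt{L/\Lambda}$ and $J_*=\lceil\ln(16\Lambda)/\theta\rceil$.
\item Let $V=\{\pm2e_u:u\in\U\}$, where $e_u$ is a standard basis vector of $\R^\U$. For $v\in V$, let $T_v(x)=(1-\theta)x+\theta v$.
\item Draw $J\in\{0,\dots,J_*\}$ with $\Pr[J=j]$ proportional to $\eta^j$. Draw $v_1,\dots,v_J$ independently and uniformly from $V$.
\item Put $\tilde x=T_{v_J}\circ\dots\circ T_{v_1}(x_D)$.
\end{enumerate}
{\bf Queries.} Answer every softmax query at $\tilde x$, using fresh randomness.
\end{minipage}}
\caption{The phantom oracle. The choices made during setup are not revealed.}
\label{fig:oracle}
\end{figure}

In Figure~\ref{fig:oracle}, the vector $\tilde x$ has at most $n+O(\sqrt\Lambda\log(2\Lambda))$ nonzero entries. We store it as a list, and each score $\ip{g_i}{\tilde x}$ takes that many evaluations of $g_i$.

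\begin{theorem}[Pure composition]\label{thm:comp}
An algorithm of cost $\Lambda$ that accesses $D$ only through the phantom oracle is $(9\sqrt{\Lambda L}/n)$-differentially private. Moreover, $\tilde x=x_D$ with probability at least $1-\eta$.
\end{theorem}

\begin{proof}
The second assertion holds because $\Pr[J=0]\ge1/\sum_{j\ge0}\eta^j=1-\eta$.

For privacy, fix the algorithm's own randomness and a complete sequence of answers. These determine all of its queries and its output. It suffices to compare the probabilities of this sequence under adjacent databases. Let $p(x)>0$ be its probability when every query is answered at $x$. Then $\ln p$ is a sum of terms
\[
\lambda\ip{g_i}x-\ln\sum_{i'}\exp(\lambda\ip{g_{i'}}x),
\]
one for each query. Let $I$ denote a random answer to that query at $x$. In a direction $h$, the term has first derivative $\lambda(\ip{g_i}h-\E\ip{g_I}h)$ and second derivative $-\lambda^2\operatorname{Var}\ip{g_I}h$. We have $|\ip{g_{i'}}h|\le\|h\|_1$ and $\sum\lambda\le\sum\lambda^2\le\Lambda$. Hence, everywhere on $\R^\U$,
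\begin{equation}\label{eq:deriv}
|\partial_h\ln p|\le2\Lambda\|h\|_1,\qquad\partial_h^2\ln p\ge-\Lambda\|h\|_1^2 .
\end{equation}
If $\Lambda\le L$, the first inequality bounds the privacy loss by $4\Lambda/n\le4\sqrt{\Lambda L}/n$. So assume $\Lambda>L$, which gives $\theta<1/2$. Define
\[
p_0=p,\qquad p_{j+1}(x)=\E_{v\in V}\,p_j(T_vx),\qquad F=\sum_{j=0}^{J_*}\eta^jp_j .
\]
Thus $p_j(x)$ is the average of $p(Tx)$ over all compositions $T$ of $j$ maps $T_v$. Each such $T$ is affine, with linear part $(1-\theta)^j$ times the identity. The probability of the fixed answer sequence on $D$ is $F(x_D)$ times a constant that does not depend on $D$.

\begin{claim}\label{cl:curv}
For all $x,h\in\R^\U$,
\[
\ln F(x+h)\ge\ln F(x)+\ip{\nabla\ln F(x)}h-\Lambda\|h\|_1^2/2 .
\]
\end{claim}
\begin{proof}
For each composition $T$, the function $s\mapsto p(T(x+sh))\exp(\Lambda\|h\|_1^2s^2/2)$ is log-convex, by the second inequality in~\eqref{eq:deriv}. Positive combinations of log-convex functions are log-convex, by H\"older's inequality. So $s\mapsto\ln F(x+sh)+\Lambda\|h\|_1^2s^2/2$ is convex. At $s=1$ it lies above its tangent at $s=0$.
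\end{proof}

\begin{claim}\label{cl:step}
If $\|x\|_1\le2$ and $v\in V$, then $F(T_vx)\le e^LF(x)$.
\end{claim}
\begin{proof}
Both $x$ and $T_vx$ have norm at most $2$. A composition of $J_*$ maps therefore sends them to points at distance at most $4(1-\theta)^{J_*}\le1/(4\Lambda)$. By the first inequality in~\eqref{eq:deriv}, $p_{J_*}(T_vx)\le e^{1/2}p_{J_*}(x)$. This holds for every $v$, so $p_{J_*+1}(x)\le2p_{J_*}(x)$. Consequently
\[
\E_{v\in V}F(T_vx)=\sum_{j=0}^{J_*}\eta^jp_{j+1}(x)\le\frac{F(x)}\eta+2\eta^{J_*}p_{J_*}(x)\le\Big(\frac1\eta+2\Big)F(x)\le\frac2\eta F(x).
\]
Since $F>0$ and $|V|=2|\U|$, each $F(T_vx)$ is at most $(4|\U|/\eta)F(x)$.
\end{proof}

Now let $\|x\|_1\le1$ and $w=\nabla\ln F(x)$. Choose $v\in V$ with $\ip wv=2\|w\|_\infty$, and put $h=T_vx-x=\theta(v-x)$. Then $\ip wh\ge\theta\|w\|_\infty$ and $\|h\|_1\le3\theta$. Claims~\ref{cl:curv} and~\ref{cl:step} give
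\[
\|w\|_\infty\le\frac L\theta+\frac{9\Lambda\theta}2=\frac{17}4\sqrt{\Lambda L}.
\]
For adjacent $D,D'$, the segment from $x_D$ to $x_{D'}$ lies in the unit $\ell_1$ ball and has length at most $2/n$. Integrating along it gives $|\ln F(x_D)-\ln F(x_{D'})|\le9\sqrt{\Lambda L}/n$.
\end{proof}

\begin{corollary}[Counting queries]\label{cor:sq}
Let $m\ge1$ be an integer, let $\tau\in(0,1/2]$, and put $M=m\ln(8m/\beta)$. Suppose
\[
n\ge\frac{34}{\eps\tau}\sqrt{M\cdot\min\{M,\ \ln(16|\U|/\beta)\}} .
\]
Then there is an $\eps$-differentially private oracle that answers $m$ adaptive counting queries, with values in $[0,1]$, in time $\poly(n,d,M,1/\tau)$. There is an event $\Gamma$ of probability at least $1-\beta/4$, determined before the first query, conditioned on which:
\begin{enumerate}
\item each answer is drawn afresh from a distribution that depends only on $D$ and the query; and
\item each answer has error more than $\tau$ with probability at most $\beta/(4m)$.
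\end{enumerate}
\end{corollary}

\begin{proof}
If the minimum equals $M$, add Laplace noise of scale $m/(\eps n)$ to each answer and clip to $[0,1]$. This is $\eps$-differentially private~\cite{DMNS06}. The error exceeds $\tau$ with probability at most $e^{-\eps n\tau/m}\le\beta/(4m)$, and $\Gamma$ can be the sure event.

Otherwise let $r=\lceil13\tau^{-2}\ln(8m/\beta)\rceil$, and use the phantom oracle with $\eta=\beta/4$ and $\Lambda=mr\le14M/\tau^2$. For a counting query $g$, ask the softmax query $(g,-g)$ with $\lambda=1$ a total of $r$ times, reading the two answers as $+1$ and $-1$. Clip the average to $[0,\tanh1]$ and return its inverse hyperbolic tangent. Privacy follows from Theorem~\ref{thm:comp}, since $9\sqrt{14}<34$.

Let $\Gamma$ be the event $\tilde x=x_D$. Given $\Gamma$, the signs are independent with mean $\tanh\ip g{x_D}$. The derivative of $\tanh$ exceeds $0.4$ on $[0,1]$. By Hoeffding's inequality, the error exceeds $\tau$ with probability at most $2\exp(-r(0.4\tau)^2/2)\le\beta/(4m)$.
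\end{proof}

\subsection{The reduction}

\paragraph{Setting of parameters.}
In addition to the parameters of Theorem~\ref{thm:main}, let
\[
\tau=\frac1{10K},\qquad s_1=\lceil18\ln(32K/\beta)\rceil,\qquad s_2=6b+\lceil24\ln(8K/\beta)\rceil .
\]
The algorithm in Figure~\ref{fig:red} reads entries of a table $a\colon\Q\to[0,1]$ of approximate answers. The \emph{candidates} for $i\in[K]$ are $(i-\frac34)/K$ and $(i-\frac14)/K$. For a candidate $t$, let
\[
A_t=\{q\in\Q:|a(q)-t|>2\tau\}.
\]
Distinct candidates are at least $1/(2K)>4\tau$ apart. So each $q$ lies outside at most one of the $2K$ sets $A_t$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
{\bf Input:} access to $G$, to a table $a$, and to the learner $\Le$.
\begin{enumerate}
\item Draw $s_1$ samples from $G$. For each $i\in[K]$, let $t_i$ be a candidate for $i$ that maximizes the fraction of these samples in $A_{t_i}$. Call this fraction $\hat Z_i$; it is at least $1/2$.
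\item Draw a fresh pool of $s_2$ samples from $G$.
\item For each $i\in[K]$, run $\Le(n',t_i,\gamma',\beta')$ to obtain $h_i$, as follows.
\begin{itemize}
\item Its examples are the first $b$ members of the pool that lie in $A_{t_i}$, each labeled by $\I\{a(q)>t_i\}$.
\item An oracle call on $q$ returns $(G[q]/\hat Z_i,\ \I\{a(q)>t_i\})$ if $q\in A_{t_i}$ and $G[q]>0$. Otherwise it returns $(0,\bot)$.
\item If there are too few examples, or $\Le$ exceeds its query or time bound, put $h_i=0$.
\end{itemize}
\item Output $S=\frac1K\sum_{i=1}^Kh_i$.
\end{enumerate}
\end{minipage}}
\caption{From a table of approximate answers to a synopsis.}
\label{fig:red}
\end{figure}

\begin{lemma}[Accuracy]\label{lem:table}
Fix any table with $|a(q)-f^D(q)|\le\tau$ for all $q$. With probability at least $1-\beta/2$, the output satisfies $\Pr_{q\sim G}[|S(q)-f^D(q)|>\alpha]\le\gamma$.
\end{lemma}

\begin{proof}
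We start with the subsampling argument of~\cite{BLR08,HRS12}. Draw $n'$ records from $D$ with replacement. Since $2|\Q|e^{-2n'\tau^2}\le1/2$, Hoeffding's inequality shows that some outcome $D'$ has $|f^{D'}-f^D|\le\tau$ everywhere. Fix such a $D'$. Then $|a-f^{D'}|\le2\tau$ everywhere, and so
\begin{equation}\label{eq:labels}
\I\{a(q)>t\}=f^{D'}_t(q)\qquad\text{for all }q\in A_t .
\end{equation}

Except with probability $4Ke^{-s_1/18}\le\beta/8$, Step~1 estimates all $2K$ values $G(A_t)$ to within $1/6$. Fix such an outcome of Step~1. Let $Z_i=G(A_{t_i})$, and let $G_i$ be $G$ conditioned on $A_{t_i}$. Then $Z_i\ge1/3$, so $G_i$ lies in the $3$-smooth extension of $\GQ$. On $A_{t_i}$ we have $G[q]/\hat Z_i=(Z_i/\hat Z_i)G_i[q]$, and $Z_i/\hat Z_i\in[2/3,4/3]$.

Imagine the pool extended to an infinite independent sequence. For each $i$, its first $b$ members in $A_{t_i}$ are independent draws from $G_i$. By~\eqref{eq:labels}, the $i$th run of $\Le$ then has approximate $G_i$-restricted access to $f^{D'}_{t_i}$. All $K$ runs succeed except with probability $K\beta'=\beta/4$. By a Chernoff bound, the actual pool has at least $s_2/6\ge b$ members in every $A_{t_i}$, except with probability $Ke^{-s_2/24}\le\beta/8$. The three failure probabilities sum to at most $\beta/2$.

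Suppose none of these failures occurs. Call $q$ \emph{bad} if, for some $i$, we have $q\in A_{t_i}$ and $h_i(q)\ne\I\{a(q)>t_i\}$. The bad queries have $G$-mass at most $\sum_iZ_i\gamma'\le\gamma$. For any other $q$, the equality $h_i(q)=\I\{a(q)>t_i\}$ holds for all but at most one $i$. Since $(i-1)/K<t_i<i/K$, the number of $i$ with $t_i<a(q)$ is within $1$ of $Ka(q)$. Hence $|S(q)-f^D(q)|\le2/K+\tau\le\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On every execution, Figure~\ref{fig:red} reads at most $m_0$ distinct entries of the table. Here $m_0=s_1+s_2$ if $\Le$ uses only examples, and $m_0=s_1+s_2+Kb$ otherwise. In both cases $m_0=O(m)$. The first time $a(q)$ is read, we obtain it by sending $P(q,\cdot)$ to the oracle of Corollary~\ref{cor:sq}, set up for $m_0$ queries, and we store the answer. For large enough $C$, condition~\eqref{eq:main} implies the hypothesis of that corollary. There is no other access to $D$, so the algorithm is $\eps$-differentially private. The running time is as claimed.

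For accuracy, condition on $\Gamma$. By the first property in Corollary~\ref{cor:sq}, we may imagine that all entries $a(q)$ are drawn in advance, independently of each other and of the randomness in Figure~\ref{fig:red}. Let $a^*$ be obtained from $a$ by replacing each entry whose error exceeds $\tau$ with $f^D(q)$. Lemma~\ref{lem:table} applies to every outcome of $a^*$. With the same randomness, the executions on $a$ and $a^*$ agree unless the former reads a replaced entry. Each newly read entry is independent of the history, so this has probability at most $m_0\cdot\beta/(4m_0)$. Including the failure of $\Gamma$, the total failure probability is at most $\beta/4+\beta/4+\beta/2=\beta$.
\end{proof}

\subsection{Optimality among black-box reductions}

We use the fingerprinting method~\cite{BUV14,DSSUV15}, amplified by group privacy as in Steinke and Ullman~\cite{SU16}. The added step is to hide each fingerprint at a random point of $\U$. An algorithm that makes few calls to $P$ is unlikely to find a fingerprint that is absent from its input.

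\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $r=\lfloor d/(8\eps)\rfloor\ge d/(16\eps)$. Divide the $n$ positions of the database into $N=\lceil n/r\rceil$ groups of size at most $r$. If $N>b$, then $n>br$ and we are done. So assume $N\le b$.

Draw $\pi_1,\dots,\pi_b$ independently and uniformly from $[-1,1]$. Given these, draw independent signs $y_{ij}$ with mean $\pi_j$, for $i\in[N]$ and $j\in[b]$. Fix $u_0\in\U$, and choose distinct $u_1,\dots,u_N\in\U\setminus\{u_0\}$ uniformly at random. Put $P(j,u_i)=(1+y_{ij})/2$ for $i\in[N]$, and $P=0$ elsewhere. Let $D$ hold $u_i$ in every position of group $i$. For an output $S$, define
\[
a_j=2S(j)-1,\qquad Y_i=\sum_{j=1}^ba_j(y_{ij}-\pi_j).
\]

\emph{Some group is correlated with the output.} Run $\A^P(D)$. Fix $j$, and let $\phi(z)=\E[a_j\mid\pi_j=z]$. Differentiating the probability $\prod_i(1+y_{ij}z)/2$ of the $j$th column gives
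\[
\E\Big[a_j\sum_i(y_{ij}-z)\ \Big|\ \pi_j=z\Big]=(1-z^2)\phi'(z).
\]
By integration by parts, the average of the right side over $z$ is $2\E[\pi_ja_j]$. Let $\bar y_j=2f^D(j)-1$, so that $\E[\pi_j\bar y_j]=\E[\pi_j^2]=1/3$. Accuracy gives $\frac1b\sum_j\E|a_j-\bar y_j|\le2\cdot\frac3{36}=\frac16$. Therefore $\sum_i\E Y_i\ge2b(\frac13-\frac16)=b/3$. Fix $i$ with $\E Y_i\ge b/(3N)$. Since $Y_i\le2b$,
\begin{equation}\label{eq:trace}
\Pr[Y_i\ge b/(6N)]\ge1/(12N).
\end{equation}

\emph{Removing the group.} Let $D'$ be $D$ with group $i$ replaced by copies of $u_0$. Let $P'$ be $P$ with $P(\cdot,u_i)$ set to zero. Given the other points and the execution $\A^{P'}(D')$, the point $u_i$ is uniform among $2^d-N\ge2^{d-1}$ possibilities. That execution therefore calls the oracle at $u_i$ with probability at most $2^{1-d/2}$. Otherwise it coincides with $\A^P(D')$.

Given $\pi$ and the output of $\A^{P'}(D')$, the signs $y_{i1},\dots,y_{ib}$ are independent with means $\pi_j$. By Hoeffding's inequality, this output has $Y_i\ge b/(6N)$ with probability at most $e^{-b/(72N^2)}$. For each fixed $\pi$, $y$ and $u_1,\dots,u_N$, the databases $D$ and $D'$ differ in at most $r$ records, and $\eps r\le d/8$. Privacy of $\A^P$ and~\eqref{eq:trace} now give
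\[
\frac1{12N}\le e^{d/8}\Big(e^{-b/(72N^2)}+2^{1-d/2}\Big).
\]
Since $N\le2^{d/8}$ and $d\ge32$, we have $e^{d/8}2^{1-d/2}\le1/(24N)$. Thus $e^{b/(72N^2)}\le24Ne^{d/8}\le e^d$, that is, $N\ge\sqrt{b/(72d)}$. In particular $N\ge2$, and
\[
n>(N-1)r\ge\frac{Nd}{32\eps}\ge\frac{\sqrt{bd}}{300\eps}.\qedhere
\]
\end{proof}

\section{First Application: Data Release for $k$-way Conjunctions}

Here $\Q=\{q\subseteq[d]:|q|\le k\}$ and $P(q,u)=\prod_{j\in q}u_j$. Let $\mathcal I$ be the family of subsets of $[d]$ of size at most $\lceil k/2\rceil$, and let $N=|\mathcal I|\le(d+1)^{\lceil k/2\rceil}$. The following implies Theorem~\ref{thm:intro-k}.

\begin{theorem}\label{thm:kway}
For every $k\ge1$ there is an $\eps$-differentially private algorithm, running in time $\poly(n,N)$, that with probability $1-\beta$ answers every $q\in\Q$ to within $\alpha$, provided that
\[
n\ge\frac{C\sqrt{N\ln N\cdot(d+\ln(1/\beta))}\cdot\ln(N/\alpha\beta)}{\eps\alpha^2}.
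\]
\end{theorem}

The algorithm repeatedly selects a badly answered query and updates its hypothesis, as in~\cite{HLM12}. The hypothesis lies in a semidefinite relaxation, as in~\cite{DNT15}. The update is matrix multiplicative weights~\cite{AK07}, with the diagonal kept bounded as in~\cite{HKS12}. The new ingredient is that Theorem~\ref{thm:comp} pays for the selections.

\begin{proof}
\emph{A potential function.} Index matrices by $\mathcal I\cup\{\star\}$. For $S,T\in\mathcal I$, put $X^*_{ST}=f^D(S\cup T)$. This block is an average of matrices $zz^\top$ with $z\in\zo^{\mathcal I}$. Choose $X^*_{\star\star}\ge0$ so that $\tr X^*=N$, and let the other entries be zero. Then $X^*\succeq0$.

The algorithm maintains a symmetric matrix $\Theta$, initially zero, and the hypothesis $X=Ne^\Theta/\tr e^\Theta$. Let
\[
\Phi(\Theta)=N\ln\tr e^\Theta-\ip\Theta{X^*}.
\]
Then $\Phi(0)=N\ln(N+1)$, and $\Phi\ge0$ because $\ip\Theta{X^*}\le N\lambda_{\max}(\Theta)$. Let $A$ be symmetric with $\|A\|\le1$. The Golden--Thompson inequality $\tr e^{\Theta+A}\le\tr(e^\Theta e^A)$ and the bound $e^A\preceq I+A+A^2$ give
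\begin{equation}\label{eq:pot}
\Phi(\Theta+A)-\Phi(\Theta)\le\ip A{X-X^*}+\ip{A^2}X .
\end{equation}
For each $q\in\Q$, fix $S,T\in\mathcal I$ with $S\cup T=q$. Put $E_q=(e_Se_T^\top+e_Te_S^\top)/2$ and $X(q)=\ip{E_q}X$. Note that $\ip{E_q}{X^*}=f^D(q)$.

\emph{The algorithm.} Let
\[
\xi=\alpha/6,\qquad R=\lceil18N\ln(N+1)/\alpha^2\rceil,\qquad\lambda=9\ln(4|\Q|R/\beta)/\alpha .
\]
Set up the phantom oracle with $\Lambda=R\lambda^2$ and $\eta=\beta/2$. In each round $t=1,\dots,R$:
\begin{enumerate}
\item While some $S\in\mathcal I$ has $X_{SS}>2$, subtract $\frac14e_Se_S^\top$ from $\Theta$. Call the resulting hypothesis $X_t$.
\item Ask the softmax query with parameter $\lambda$ and functions
\[
g_{q,\sigma}(u)=\sigma\,(P(q,u)-X_t(q))/3,\qquad q\in\Q,\ \sigma=\pm1 .
\]
On answer $(q,\sigma)$, add $\xi\sigma E_q$ to $\Theta$.
\end{enumerate}
Output $\frac1R\sum_tX_t(q)$, clipped to $[0,1]$, for each $q$.

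\emph{Privacy and time.} The matrix $X_t$ is positive semidefinite with diagonal at most $2$ on $\mathcal I$. So $|X_t(q)|\le2$ and $\ip{E_q^2}{X_t}\le2$. In particular, $g_{q,\sigma}$ takes values in $[-1,1]$. By Theorem~\ref{thm:comp}, the algorithm is $\eps$-differentially private once $n\ge9\lambda\sqrt{R\ln(8|\U|/\beta)}/\eps$. This follows from our assumption on $n$, as $|\Q|\le N^2$.

By~\eqref{eq:pot}, an update in Step~1 with $X_{SS}=y>2$ changes $\Phi$ by at most $-(y-1)/4+y/16\le-1/8$. An update in Step~2 changes it by at most
\begin{equation}\label{eq:drop}
-\xi\sigma\,(f^D(q)-X_t(q))+2\xi^2,
\end{equation}
which is at most $1$. So every execution makes at most $8(\Phi(0)+R)$ updates in Step~1.

\emph{Accuracy.} Condition on $\tilde x=x_D$, which has probability at least $1-\beta/2$. Let $\Delta_t=\max_q|f^D(q)-X_t(q)|$. The answer in round $t$ has $\sigma(f^D(q)-X_t(q))<\Delta_t-\alpha/3$ with probability at most $2|\Q|e^{-\lambda\alpha/9}=\beta/(2R)$. Suppose this never happens. Summing~\eqref{eq:drop} and using $\Phi\ge0$ gives
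\[
\frac1R\sum_t\Delta_t\le\frac{\Phi(0)}{\xi R}+2\xi+\frac\alpha3\le\alpha .
\]
The left side bounds the error of the output on every query.
\end{proof}

\begin{remark}\label{rem:tuv}
Suppose the AND of $k$ bits is approximated to within $\alpha/2$ on $\zo^k$ by a multilinear polynomial of degree $r$, whose coefficients have absolute sum $W$. Then it suffices to release the $r$-way conjunctions with error $\alpha/(2W)$. For fixed $k$ and $\alpha$, Theorem~\ref{thm:kway} does this with $\tilde O(d^{(\lceil r/2\rceil+1)/2}/\eps)$ records. Adding Laplace noise to each coefficient, as in~\cite{TUV12}, needs about $d^r/\eps$.
\end{remark}

\section{Second Application: Data Release for All Conjunctions}

We now prove Theorem~\ref{thm:all}. Let $Z(u)=\{j:u_j=0\}$, so that $u$ satisfies $q$ exactly when $Z(u)\cap q=\emptyset$. We need one result on polynomial approximation.

\begin{fact}[Buhrman, Cleve, de Wolf and Zalka~\cite{BCWZ99}]\label{fact:poly}
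For every integer $w\ge1$ and every $\zeta\in(0,1/2]$, there is a real polynomial $s$ of degree at most $\min\{w,O(\sqrt{w\log(1/\zeta)})\}$ with $s(0)=1$ and $|s(y)|\le\zeta$ for $y=1,\dots,w$.
\end{fact}

\paragraph{Setting of parameters.}
Let $w=\lceil d^{2/3}\ln^{1/3}(3/\alpha)\rceil$ and $h=\lceil(2d/w)\ln(3/\alpha)\rceil$. Take $s$ from Fact~\ref{fact:poly} with $\zeta=\alpha/3$, and let $r\ge1$ be its degree. Both $h$ and $r$ are $O(d^{1/3}\log^{2/3}(1/\alpha))$. Write $s(y)=\sum_{i\le r}c_i\binom yi$. The coefficient $c_i$ is the $i$th forward difference of $s$ at $0$, and $r\le w$, so $|c_i|\le2^i$. All estimates below are counting queries with tolerance
\[
\tau=\frac\alpha{12(2d+2)^r}\le\frac{\alpha w}{12d}.
\]

\subsection{A private decision tree}

A node of the tree is a pair $(T,F)$ of disjoint subsets of $[d]$. It is responsible for the queries with $T\subseteq q\subseteq T\cup F$. The root is $(\emptyset,[d])$. At a node, a record $u$ is \emph{alive} if $Z(u)\cap T=\emptyset$. An alive record is \emph{wide} if $|Z(u)\cap F|>w$, and \emph{narrow} otherwise. Let $W$ be the fraction of records that are wide. For $j\in F$, let $W_j$ be the fraction that are wide and have $j\in Z(u)$.

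At each node we obtain estimates $\hat W_j$ for all $j\in F$. The node is a leaf if $|T|=h$ or if no estimate exceeds $\alpha w/(4d)$. Otherwise we take $j$ with the largest estimate and branch on whether $j\in q$. The children are $(T\cup\{j\},F\setminus\{j\})$ and $(T,F\setminus\{j\})$.

Every path has length at most $d$ and takes the first child at most $h$ times. So, whatever the estimates are, the tree has at most $(d+1)^h$ leaves.

\begin{lemma}\label{lem:wide}
If all estimates are within $\tau$, then $W\le\alpha/3$ at every leaf.
\end{lemma}

\begin{proof}
At every node, $wW\le\sum_{j\in F}W_j$. If no estimate exceeds $\alpha w/(4d)$, this gives $wW\le\alpha w/4+d\tau\le\alpha w/3$.

At an internal node, the chosen $j$ has $\hat W_j>3\tau$, and so $W_j>2\tau$. Hence $wW/d\le\max_iW_i\le W_j+2\tau\le2W_j$. The set of wide records can only shrink along a path. In the first child, it loses all the records counted by $W_j$. So each step to a first child multiplies $W$ by at most $e^{-w/(2d)}$, and after $h$ such steps $W\le\alpha/3$.
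\end{proof}

\subsection{The synopsis}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
At a leaf $(T,F)$, and for $B\subseteq F$ with $|B|\le r$, let $\nu_B$ be the fraction of records that are narrow and have $B\subseteq Z(u)$. We obtain an estimate $\hat\nu_B$ of each. The synopsis consists of the tree and these estimates. To answer $q$, follow the tree to the leaf $(T,F)$ responsible for $q$, and return
\[
\sum_{B\subseteq q\cap F,\ |B|\le r}c_{|B|}\,\hat\nu_B ,
\]
clipped to $[0,1]$.

Every execution asks at most $m=4(d+1)^{h+r}$ counting queries. We answer them by Corollary~\ref{cor:sq}, whose hypothesis follows from the assumed bound on $n$. This gives privacy and the running time. With probability at least $1-\beta$, all estimates are within $\tau$. Assume this, and fix any $q$.

Records that are not alive at the leaf of $q$ do not satisfy $q$. By Lemma~\ref{lem:wide}, wide records contribute at most $\alpha/3$ to $f^D(q)$. For a narrow record, $y=|Z(u)\cap q\cap F|$ lies in $\{0,\dots,w\}$, and $y=0$ exactly when $u$ satisfies $q$. Therefore
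\[
s(y)=\sum_{B\subseteq q\cap F,\ |B|\le r}c_{|B|}\,\I\{B\subseteq Z(u)\}
\]
is within $\alpha/3$ of $P(q,u)$. Summing over the narrow records shows that $\sum_Bc_{|B|}\nu_B$ is within $2\alpha/3$ of $f^D(q)$. Replacing $\nu_B$ by $\hat\nu_B$ adds error at most $2^r(d+1)^r\tau\le\alpha/3$.
\end{proof}

\section{Conclusion and open problems}

For efficient black-box reductions from pure private data release to learning, the database size needed at constant accuracy is $\sqrt{bd}/\eps$, up to a factor $O(\sqrt{\log b})$, throughout the range of Theorem~\ref{thm:lower}. Further polynomial savings must therefore use more about the queries than their learnability.

We have not resolved the question in~\cite{HRS12} of whether conjunctions can be released efficiently, with constant error, from $\poly(d)$ records. A more modest question is also open.

\begin{openQ}
For constant error and large fixed $k$, can all $k$-way conjunctions be privately released from $d^{o(\sqrt k)}$ records in time $d^{O(k)}$?
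\end{openQ}

\begin{thebibliography}{DSSUV15}\small

\bibitem[AK07]{AK07} S.~Arora and S.~Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.

\bibitem[BCWZ99]{BCWZ99} H.~Buhrman, R.~Cleve, R.~de Wolf and C.~Zalka. Bounds for small-error and zero-error quantum algorithms. FOCS 1999.

\bibitem[BLR08]{BLR08} A.~Blum, K.~Ligett and A.~Roth. A learning theory approach to non-interactive database privacy. STOC 2008.

\bibitem[BUV14]{BUV14} M.~Bun, J.~Ullman and S.~Vadhan. Fingerprinting codes and the price of approximate differential privacy. STOC 2014.

\bibitem[CTUW14]{CTUW14} K.~Chandrasekaran, J.~Thaler, J.~Ullman and A.~Wan. Faster private release of marginals on small databases. ITCS 2014. arXiv:1304.3754.

\bibitem[DKR25]{DKR25} I.~Diakonikolas, D.~M.~Kane and L.~Ren. Faster algorithms for agnostically learning disjunctions and their implications. arXiv:2504.15244, 2025.

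\bibitem[DMNS06]{DMNS06} C.~Dwork, F.~McSherry, K.~Nissim and A.~Smith. Calibrating noise to sensitivity in private data analysis. TCC 2006.

\bibitem[DNT15]{DNT15} C.~Dwork, A.~Nikolov and K.~Talwar. Efficient algorithms for privately releasing marginals via convex relaxations. \emph{Discrete Comput. Geom.}, 2015. arXiv:1308.1385.

\bibitem[DRV10]{DRV10} C.~Dwork, G.~N.~Rothblum and S.~Vadhan. Boosting and differential privacy. FOCS 2010.

\bibitem[DSSUV15]{DSSUV15} C.~Dwork, A.~Smith, T.~Steinke, J.~Ullman and S.~Vadhan. Robust traceability from trace amounts. FOCS 2015.

\bibitem[Fit26]{Fit26} J.~Fitzsimons. Pure-DP statistical query release at the conjectured square-root rate. arXiv:2607.20418, 2026.

\bibitem[HKS12]{HKS12} E.~Hazan, S.~Kale and S.~Shalev-Shwartz. Near-optimal algorithms for online matrix prediction. COLT 2012.

\bibitem[HLM12]{HLM12} M.~Hardt, K.~Ligett and F.~McSherry. A simple and practical algorithm for differentially private data release. NIPS 2012.

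\bibitem[HRS12]{HRS12} M.~Hardt, G.~N.~Rothblum and R.~A.~Servedio. Private data release via learning thresholds. SODA 2012. arXiv:1107.2444.

\bibitem[HT10]{HT10} M.~Hardt and K.~Talwar. On the geometry of differential privacy. STOC 2010.

\bibitem[KS04]{KS04} A.~R.~Klivans and R.~A.~Servedio. Learning DNF in time $2^{\tilde O(n^{1/3})}$. \emph{J. Comput. Syst. Sci.}, 2004.

\bibitem[LWMW25]{LWMW25} Y.~Lin, E.~Wang, Y.-A.~Ma and Y.-X.~Wang. Purifying approximate differential privacy with randomized post-processing. 2025.

\bibitem[MT07]{MT07} F.~McSherry and K.~Talwar. Mechanism design via differential privacy. FOCS 2007.

\bibitem[Nik23]{Nik23} A.~Nikolov. Private query release via the Johnson--Lindenstrauss transform. SODA 2023.

\bibitem[Pure26]{Pure26} Pure privacy for structured problems in polynomial time. arXiv:2612.34609, 2026.

\bibitem[SU16]{SU16} T.~Steinke and J.~Ullman. Between pure and approximate differential privacy. \emph{J. Privacy and Confidentiality}, 2016.

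\bibitem[TUV12]{TUV12} J.~Thaler, J.~Ullman and S.~Vadhan. Faster algorithms for privately releasing marginals. ICALP 2012. arXiv:1205.1758.

\bibitem[Ull13]{Ull13} J.~Ullman. Answering $n^{2+o(1)}$ counting queries with differential privacy is hard. STOC 2013. arXiv:1207.6945.

\bibitem[Zou26]{Zou26} Z.~Zou. Pure differentially private query release via Laplace input smoothing. arXiv:2611.04721, 2026.

\end{thebibliography}
\end{document}
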